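# Fluctuations of the height of a random partial order and of a growth model in multiple dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $H_n$ be the length of the longest chain of Poisson points in the cube $[0,n]^{d+1}$. We prove that $H_n$ deviates from its linear asymptote by at most $n^{\chi_d+o(1)}$, where $\chi_d\le 1/2-\varepsilon$ in every dimension and $\chi_d\le C(\log d/d)^{1/9}$. In particular the fluctuation exponent tends to zero as the dimension grows. The same bound controls the error in the hydrodynamic limit of Seppäläinen's multidimensional interface process. It follows that fluctuations of this process on the central limit scale come only from the initial condition.

## 1. Introduction

Seppäläinen [14] constructed a growing interface over $\mathbf R^d$ from the longest chains of a Poisson process in $\mathbf R^{d+1}$. He proved that the height at time $nt$, divided by $n$, converges to the solution of a Hamilton-Jacobi equation. That theorem gives an error $o(n)$. The subject of this paper is the size of the error, which is governed by the fluctuations of the longest chain $H_n$ in a cube of side $n$.

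For $d=1$ these fluctuations have order $n^{1/3}$, by the theorem of Baik, Deift and Johansson [3]. For $d\ge2$, Bollobás and Brightwell [7] bounded both the random fluctuations and the error in the mean by $n^{1/2}$ times logarithms. Talagrand's inequality [15] removes the logarithms from the first of these bounds. We know of no earlier bound with an exponent below $1/2$.

The exponent $1/2$ was recently passed for a different class of models, namely rotationally invariant first-passage percolation. This is due to Basu, Sidoravicius and Sly [5] in the plane and to Armstrong and Bou-Rabee [2] in all dimensions. Both obtain $1/2-\varepsilon$ for an unspecified small $\varepsilon$, and [2] has exponential tails on that scale. Their theorems do not cover the Poisson order. Physicists expect much smaller exponents in high dimension. Decay like $1/d$ is suggested in [8], and [12] conjectures the value $7/(8d+13)$.

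We prove two bounds on the exponent $\chi_d$ of the Poisson order. The first is $\chi_d\le1/2-\varepsilon$, with $\varepsilon$ independent of $d$. The second, which is the main result, is that $\chi_d$ tends to zero at a polynomial rate. We do not know of an earlier proof that the exponent vanishes in the limit of high dimension for a model of this kind.

The proofs rest on the cost of steering around an optimal path. If this cost is small, there are two nearly optimal paths that use disjoint Poisson points, and the BK inequality gives concentration. To show that the cost is small, we tilt the environment by the exponential of the optimal value. Suppose the optimal path cannot be avoided at three separated times. Then its bend between these times behaves like a free Gaussian vector under the tilt. A slightly stronger tilt shows that the bend is a little shorter than such a vector. In high dimension the two facts are incompatible.

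Several ingredients come from earlier work. Shear invariance is a standard tool for models with quadratic action; see [4], and [10], where it links transversal and energy fluctuations. Bounding fluctuations by comparison with two independent copies goes back to Dekking and Host [9]. Improving the Efron-Stein inequality by induction on scales is the strategy of [5] and [2], although our improvement has a different source. Lemma 4.2 resembles an interpolation step in [2], and Lemma 5.1 adapts the augmenting path proof of Menger's theorem. The passage from random to nonrandom fluctuations follows Alexander [1].

The results fall short of the expected truth. They give $\chi_d\le1/3$ only for large $d$, and we have not proved $\chi_d=O(1/d)$.

*Organization of the paper.* Sections 2 and 3 state the theorems. Sections 4–7 prove the corresponding bounds for a coarse-grained model, and Section 8 deduces the theorems. The coarse graining itself is carried out in a technical appendix.

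## 2. The height of a random partial order

Let $\nu=d+1$. Order $\mathbf R^\nu$ coordinatewise and put a rate 1 Poisson process on it. For $a\le b$ let $\mathbf H(a,b)$ be the largest number of Poisson points on a chain in the closed box $[a,b]$. Write $\mathbf 1=(1,\dots,1)$ and $H_n=\mathbf H(0,n\mathbf 1)$ for real $n>0$. By superadditivity, $EH_n/n$ converges to $c_\nu=\sup_n EH_n/n\in(0,\infty)$. Set

$$G(z)=c_\nu(z_1\cdots z_\nu)^{1/\nu},\qquad z\ge0 .$$

The law of $\mathbf H(a,b)$ depends only on the volume of the box.

Events indexed by $n$ hold *with overwhelming probability* (w.o.p.) if, for some $c>0$, they fail with probability at most $\exp(-n^c)$ for all large $n$. Define

$$\chi_d=\inf\{\chi>0:\ |H_n-c_\nu n|\le n^\chi\ \text{ w.o.p.}\}. \tag{1}$$

Theorems 3 and 9 of [7] give $\chi_d\le1/2$.

**Theorem 2.1.** *There are absolute constants $\varepsilon>0$ and $C<\infty$ such that, for every $d\ge2$,*

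$$\chi_d\le\min\Big\{\frac12-\varepsilon,\ C\Big(\frac{\log d}{d}\Big)^{1/9}\Big\}.$$

Let $\chi>\chi_d$. Since $H_n$ is at most the number of points in the cube, $\operatorname{Var}H_n=O(n^{2\chi})$ and $EH_n=c_\nu n+O(n^\chi)$. Also, by (25) below, w.o.p. all longest chains stay within $O(n^{(1+\chi)/2})$ of the diagonal. This bound on the transversal exponent is below $3/4$ in all dimensions and tends to $1/2$.

## 3. The error in the hydrodynamic limit

The interface process of [14] starts from a nondecreasing height function $\sigma(\cdot,0)$ on $\mathbf R^d$ and evolves by

$$\sigma(x,t)=\sup_{y\le x}\{\sigma(y,0)+\mathbf H((y,0),(x,t))\}. \tag{2}$$

In (2) the box is taken open at its lower faces. This changes $\mathbf H$ by at most one and does not affect our estimates.

We make the assumptions of Theorem 4.1 of [14]. The function $u_0$ is nondecreasing and locally Lipschitz. The $\sigma_n(\cdot,0)$ are random initial states of the process. The following conditions hold for every $b\in\mathbf R^d$.

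1. $|y|^{-d/(d+1)}u_0(y)\to-\infty$ as $|y|\to\infty$ with $y\le b$.
2. $n^{-1}\sigma_n(nb,0)\to u_0(b)$ almost surely.
3. For every $A>0$, almost surely there are finite $M$ and $n_0$ such that $\sigma_n(ny,0)\le-An|y|^{d/(d+1)}$ whenever $n\ge n_0$, $y\le b$ and $|y|\ge M$.

Define

$$u(x,t)=\sup_{y\le x}\{u_0(y)+G(x-y,t)\},\qquad u_n(x,t)=\sup_{y\le x}\{n^{-1}\sigma_n(ny,0)+G(x-y,t)\}. \tag{3}$$

Let $\mathcal I(x,t)$ be the set of maximizers in the first formula. The theorem of [14] says that $n^{-1}\sigma_n(nx,nt)\to u(x,t)$ almost surely. The function $u_n$ is the deterministic evolution of the random initial state.

**Theorem 3.1.** *Assume 1–3 and let $\chi_d<\chi<1$. Almost surely, for every compact $\mathcal K\subseteq\mathbf R^d\times[0,\infty)$,*

$$\sup_{(x,t)\in\mathcal K}|\sigma_n(nx,nt)-nu_n(x,t)|=o(n^\chi). \tag{4}$$

*Moreover, let $\zeta_n(x,t)=n^{-\chi}\{\sigma_n(nx,nt)-nu(x,t)\}$.*

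*(a) If the fields $\zeta_n(\cdot,0)$ are almost surely bounded on compact sets as $n\to\infty$, then so are the fields $\zeta_n$.*

*(b) Suppose $\zeta_n(\cdot,0)$ converges in distribution, for locally uniform convergence, to a continuous field $\zeta$. Then for each $x$ and $t>0$, $\zeta_n(x,t)$ converges in distribution to $\max_{y\in\mathcal I(x,t)}\zeta(y)$.*

By Theorem 2.1 the value $\chi=1/2$ is allowed in every dimension. So on the central limit scale the dynamics only transports the initial fluctuations along characteristics. For $d=1$ this was proved in [13].

## 4. A coarse-grained model

In Sections 4–7, $C$ and $c$ denote positive *absolute* constants.

### 4.1. Definition

Let $N$ be a power of 2, always assumed large in terms of $d$. Let $\Pi_1,\dots,\Pi_N$ be i.i.d. homogeneous Poisson processes on $\mathbf R^d\times[0,1]$. Step $k$ has weights $W_k(x,y)=W(\Pi_k;x,y)$ for $x,y\in\mathbf R^d$. We assume two properties.

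**(W1)** $|W|\le1$. The function $W$ is upper semicontinuous in $(x,y)$ and nondecreasing in the configuration. It depends only on the points in the tube $\{(z,s):|z-(1-s)x-sy|\le1\}$.

**(W2)** For $|v|,|v'|\le N^4$, the field $W_1$ can be coupled with a copy $\widetilde W_1$ so that, with probability at least $1-N^{-\log N}$,

$$|W_1(x+v,y+v')-\widetilde W_1(x,y)|\le N^{-4}\qquad\text{for all }|x|,|y|\le N^4 .$$

Let $I=[i,i+r]\subseteq[0,N]$ be a dyadic interval with integer ends. Its dyadic subintervals of length $2^{-j}r\ge1$ are said to have *level* $j$. A *path* is a map $\beta:I\cap\mathbf Z\to\mathbf R^d$. Put

$$\langle\beta,\phi\rangle=\sum_k(\beta_k-\beta_{k-1})\cdot(\phi_k-\phi_{k-1}),\qquad\|\beta\|^2=\langle\beta,\beta\rangle .$$

For a scalar function $e$ the same formula defines a vector $\langle\beta,e\rangle\in\mathbf R^d$.

A *problem of length $r$* is given by upper semicontinuous functions $f_\pm:\mathbf R^d\to[-\infty,\infty)$. They are not identically $-\infty$, and they equal $-\infty$ outside the ball of radius $N^3/r$. Set

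$$U(\beta)=f_-(\beta_i)+f_+(\beta_{i+r})-\tfrac12\|\beta\|^2+\sum_{k=i+1}^{i+r}W_k(\beta_{k-1},\beta_k),$$

$$F=\max_\beta U(\beta),\qquad X=F-EF .$$

Thus $|X|\le2r$. The *deficit* of a path is $\operatorname{def}\beta=F-U(\beta)$. The letter $\gamma$ denotes a maximizer. It is chosen by any measurable rule, possibly using independent randomness, and all estimates are uniform in the rule.

**Theorem 4.1.** *There are absolute constants $\varepsilon,A,d_0>0$ with the following property. Let $\chi_0=1/2-\varepsilon$, or let $d\ge d_0$ and $\chi_0=A(\log d/d)^{1/9}$. Then there are $K_d$ and $N_d$ such that, for $N\ge N_d$ and under (W1) and (W2), every problem of length $N$ satisfies*

$$E\exp\big(|X|/(K_dN^{\chi_0})\big)\le2 .$$

### 4.2. Conditioning

Let $\beta^\circ$ be $\beta$ minus the linear path with the same ends. Comparison with that linear path gives

$$\|\beta^\circ\|^2\le4r+2\operatorname{def}\beta . \tag{5}$$

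In particular, paths of deficit at most $N^2$ stay in the ball of radius $2N^3/r$.

Let $I'$ be a proper dyadic subinterval of $I$, and condition on the steps outside $I'$. Optimize over the parts of the path outside $I'$, and cut off the resulting boundary functions at radius $N^3/|I'|$. This gives the *induced problem* on $I'$. It has the same value $F$, and the restriction of $\gamma$ is a maximizer. Its paths extend to $I$ with the same deficit. Paths on $I$ of deficit at most $N^2$ restrict to $I'$ without increase of deficit.

Let $\Psi_r(t)$ be the supremum of $\log Ee^{tX}$ over all problems of length $r$. Then

$$\Psi_{2r}(t)\le2\Psi_r(t),\qquad t\in\mathbf R. \tag{6}$$

To see this, let $E_1$ and $E_2$ integrate over the two halves of the interval, and write $X=(F-E_2F)+E_2(F-E_1F)$. Bound the exponential moment of the first term conditionally on the first half. Bound that of the second term by Jensen's inequality.

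Both parts of Theorem 4.1 are proved by induction on $r$. In both cases the induction hypothesis will imply, for some $K\ge1$ and $0<\chi\le1/2$, that

$$E|X|\le K\ell^\chi\quad\text{for all problems of length }\ell<r. \tag{7}$$

**Lemma 4.2.** *Under (7), every problem of length $\ell\le r$ satisfies $E\exp(|X|/(RK\ell^\chi))\le2$, where $R\le e^{C/\chi}$.*

*Proof.* Take a power of two $M$ with $4\le M^\chi\le8$, and put $R=36M^2$. For $\ell\le M$ use $|X|\le2M$.

For $\ell>M$ argue by induction. Put $s=RK\ell^\chi$. Let $Y=2|X'|/s$, where $X'$ belongs to a problem of length $\ell/M$. Then $Ee^{2Y}\le2$ and $EY\le2/R$. The inequality $e^y-1\le\sqrt R\,y+e^{2y}/\sqrt R$ for $y\ge0$ gives $Ee^Y\le1+4/\sqrt R$. By (6), $\Psi_\ell(\pm2/s)\le4M/\sqrt R<\log2$. Hence $Ee^{2|X|/s}\le4$, and Jensen's inequality finishes the proof. □

### 4.3. Shears

A *shear* is a path $\phi$ that vanishes at both ends of $I$. Define

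$$U^\phi(\beta)=U(\beta)+\langle\beta,\phi\rangle-\tfrac12\|\phi\|^2,\qquad F^\phi=\max U^\phi .$$

Expanding the square gives

$$U^\phi(\beta+\phi)=f_-(\beta_i)+f_+(\beta_{i+r})-\tfrac12\|\beta\|^2+\sum_kW_k(\beta_{k-1}+\phi_{k-1},\beta_k+\phi_k). \tag{8}$$

For $\|\phi\|\le N$, apply (W2) independently in each step. This produces a copy $(\widetilde W,\widetilde F,\widetilde\gamma)$ of $(W,F,\gamma)$. Let $\mathcal B$ be the event that the coupling fails in some step. The maximizers $\beta$ of (8) also satisfy $\|\beta^\circ\|^2\le4r$. Therefore

$$|F^\phi-\widetilde F|\le N^{-3}\quad\text{and}\quad U^\phi(\widetilde\gamma+\phi)\ge F^\phi-1\qquad\text{off }\mathcal B. \tag{9}$$

Since $|F^\phi-\widetilde F|\le2N$ always, we also have $\|F^\phi-\widetilde F\|_{L^2}\le N^{-2}$.

Put $q=e^2N^{1-\log N}$. Replacing one field $W_k$ by zero changes $F$ or $F^\phi$ by at most 1, and makes it independent of the $k$th coupling. Hence

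$$E[e^{tF^*};\mathcal B]\le q\,Ee^{tF^*}\qquad\text{for }0\le t\le1\text{ and }F^*\in\{F,F^\phi\}. \tag{10}$$

Let $Q_t$ denote probability and expectation under the density $e^{tX}/Ee^{tX}$. Note that $Ee^{tX}\ge1$.

**Lemma 4.3.** *Let $e$ be a scalar function that vanishes at the ends of $I$, with $\|e\|\le1$. For $0<t\le1$ and $0<s<1$,*

$$Q_t\exp\big(\tfrac12st|\langle\gamma,e\rangle|^2\big)\le2(1-s)^{-d/2}. \tag{11}$$

*If $Ee^{|X|/\rho}\le2$ for some $\rho\ge1$, then for every unit vector $\xi$,*

$$P\{|\xi\cdot\langle\gamma,e\rangle|\ge x\}\le4e^{-x^2/(8\rho)}. \tag{12}$$

*Proof.* We claim that $Q_te^{t\langle\gamma,\phi\rangle}\le2e^{t\|\phi\|^2/2}$ for every shear. If $\|\phi\|\le N$, then (9) and (10) give $Ee^{tF^\phi}\le2Ee^{tF}$, and we use $U^\phi(\gamma)\le F^\phi$. If $\|\phi\|>N$, then (5) gives $\langle\gamma,\phi\rangle\le\|\phi\|^2/2$.

Take $\phi=ve$ and integrate over a centered Gaussian vector $v$ with covariance $s/t$ times the identity. This proves (11). If instead $v$ is a Gaussian multiple of $\xi$, we get the same bound for $\xi\cdot\langle\gamma,e\rangle$ with 1 in place of $d$. Take $s=1/2$ and $t=1/\rho$ in that bound. By Cauchy-Schwarz,

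$$Ee^{(\xi\cdot\langle\gamma,e\rangle)^2/(8\rho)}\le\big(2\sqrt2\,Ee^{X/\rho}\,Ee^{-X/\rho}\big)^{1/2}\le4 .\qquad\square$$

## 5. Detours

### 5.1. Cheap detours imply concentration

Two paths $\alpha,\beta$ are *apart* at time $k$ if $|\alpha_k-\beta_k|>4$. A *detour* is a pair $(S,\beta)$, where $S$ is an interval of interior times of $I$ and $\beta$ is apart from $\gamma$ throughout $S$. Its *cost* is $1+\operatorname{def}\beta$.

For $I'\subseteq I$, let $\Gamma(I')$ be the infimum of the total cost of finite families of detours whose intervals cover the interior times of $I'$. Put $\Gamma=\Gamma(I)$. Moving a single point $\gamma_k$ a distance 5, in the better of two opposite directions, gives a detour of cost at most 30. So for adjacent intervals $I',I''$,

$$\Gamma(I')\le30|I'|,\qquad\Gamma(I'\cup I'')\le\Gamma(I')+\Gamma(I'')+30 . \tag{13}$$

For dyadic $I'$, the quantity $\Gamma(I')$ is the $\Gamma$ of the induced problem.

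We use the BK inequality for a Poisson process on a bounded set [6]. It says that, for an increasing event $\mathcal A$, the probability that the configuration contains two disjoint subconfigurations in $\mathcal A$ is at most $P(\mathcal A)^2$.

**Lemma 5.1.** *Let $X'$ be an independent copy of $X$. Then $X-C(1+\Gamma)$ is stochastically dominated by $\min(X,X')$. In particular $E|X|\le C(1+E\Gamma)$.*

*Proof.* **Step 1: splicing.** Let $\alpha,\beta$ be paths. Put $Y=\alpha-\beta$ and $\Delta=1+\operatorname{def}\alpha+\operatorname{def}\beta$. Exchanging their tails between times $k-1$ and $k$ raises the sum of their deficits by at most

$$4+Y_{k-1}\cdot Y_k . \tag{14}$$

The second differences of any path $\alpha$ are at most $2\sqrt{4+\operatorname{def}\alpha}$. This is seen by replacing a point with the midpoint of its neighbors.

Suppose $|Y_k|\le4$ at an interior time $k$. Then $Y_k\cdot(Y_{k-1}+Y_{k+1})\le C\sqrt\Delta$. So one of the two exchanges next to $k$ produces paths of deficit at most $C\Delta$. Comparing their second differences at $k$ with those of $\alpha$ and $\beta$ gives $|Y_{k\pm1}|\le C\sqrt\Delta$. Hence (14) is at most $C\Delta$ for both exchanges.

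Call a change from one path to another *legal* if it occurs in a step one of whose ends is an interior time at which the two paths are not apart. Consider a path assembled from consecutive pieces of $\beta^1,\dots,\beta^n$ by legal changes. By induction on $n$, its deficit is at most $C\sum_j(1+\operatorname{def}\beta^j)$. Here we use that the path discarded at each exchange has nonnegative deficit.

**Step 2: two paths that stay apart.** Take a covering family of detours of total cost at most $\Gamma+1$. We maintain a pair $(\alpha,\beta)$ of legally assembled paths and a time $k_0$, with two properties. The paths are apart at all interior times up to $k_0$. From time $k_0$ on, $\beta$ follows $\gamma$ and $\alpha$ consists of one piece. Initially $\alpha=\beta=\gamma$ and $k_0=i$.

Let $k>k_0$ be the first interior time at which $\alpha$ and $\beta$ are not apart, and stop if there is none. Choose a detour $(S,\eta)$ of the family with $k\in S$. Let $k'<k$ be the last interior time at which $\eta$ is within distance 4 of $\alpha$ or of $\beta$.

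- If there is no such time, replace $\alpha$ by $\eta$.
- If $|\eta_{k'}-\alpha_{k'}|\le4$, replace $\alpha$ by $\eta$ after time $k'$.
- Otherwise the new $\alpha$ is the old $\beta$ up to time $k'$, followed by $\eta$. The new $\beta$ is the old $\alpha$ up to time $k-1$, followed by $\gamma$.

All these changes are legal, and the two properties hold with $k_0=\max S$. Each detour is used at most once. Each round adds at most two pieces and duplicates none. We end with two paths that are apart at all interior times and have total deficit at most $C(1+\Gamma)$.

**Step 3: disjoint tubes.** Among pairs that are apart at all interior times, take one whose total deficit is within 1 of the infimum. Exchanging tails keeps the paths apart, so (14) gives $Y_{k-1}\cdot Y_k\ge-5$. In every step other than the first and the last, it follows that

$$|(1-s)Y_{k-1}+sY_k|^2\ge8-\tfrac52>4,\qquad0\le s\le1 .$$

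Thus the tubes of the two paths are disjoint in these steps. Deleting all Poisson points outside these tubes of one path lowers its value by at most 4. So $F-C(1+\Gamma)\ge x$ implies that the increasing event $\{F\ge x\}$ occurs twice disjointly. By (5) this event depends on a bounded region, and BK gives the domination.

Finally, $E|X|\le E|X-X'|=-2E\min(X,X')$. □

### 5.2. Three blocked intervals

Call $I'$ *$\delta$-blocked* if $\Gamma(I')>\delta$. Fix integers $m\ge2$ and $J$ with $2^J\le r$. An *$m$-triple* consists of three dyadic intervals of a common level $j\le J$ and length $\ell$, whose left ends satisfy $a_2-a_1\ge m\ell$ and $a_3-a_2\ge m\ell$. The triple is blocked if all three intervals are. If a level has no $\delta$-blocked $m$-triple, then it has at most $2m$ intervals that are $\delta$-blocked.

The *tent* of a triple is the function $e\ge0$ with $\|e\|=1$ that vanishes outside $(a_1,a_3)$ and is linear on $[a_1,a_2]$ and on $[a_2,a_3]$.

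The increment of $\beta^\circ$ over a dyadic interval $I'$ equals $\sqrt{|I'|}\,\langle\beta,e_{I'}\rangle$. Here $e_{I'}$ is a scalar function that vanishes at the ends of $I$, with $\|e_{I'}\|\le1$. Given a unit vector $\xi$, define

$$\Lambda(\beta)=\max_{j\ge0}\ \max_{I'\text{ of level }j}2^{-(j-J)_+/4}\,|\xi\cdot\langle\beta,e_{I'}\rangle| .$$

Any interval is a union of at most two dyadic intervals of each length. Therefore

$$|\xi\cdot(\beta^\circ_k-\beta^\circ_{k'})|\le C\Lambda(\beta)\sqrt{\max(|k-k'|,2^{-J}r)} . \tag{15}$$

Fix an $m$-triple with tent $e$, and $1\le\tau\le N$. Use the coupling of Section 4.3 for the shear $\phi=\tau\xi e$. Write $\kappa=\xi\cdot\langle\gamma,e\rangle$ and $\Lambda=\Lambda(\gamma)$. Let $\widetilde\kappa$ and $\widetilde\Lambda$ be the same quantities for $\widetilde\gamma$.

**Lemma 5.2.** *Off $\mathcal B$ we have $\widetilde F\ge F-\tau|\kappa|-\tau^2/2-1$. If in addition the triple is $4\tau^2$-blocked, then for an absolute constant $C_1$,*

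$$|\kappa|+|\widetilde\kappa|\ge\tau-C_1\frac{\Lambda+\widetilde\Lambda+\tau}{\sqrt m}-C_1 . \tag{16}$$

*Proof.* The first claim follows from (9) and $F^\phi\ge U^\phi(\gamma)$.

For the second we may assume $|\kappa|+|\widetilde\kappa|\le\tau$. Let $\gamma'=\widetilde\gamma+\phi$. Then $\xi\cdot\langle\gamma',e\rangle=\widetilde\kappa+\tau$ and $\Lambda(\gamma')\le\widetilde\Lambda+\tau$. By (9),

$$\operatorname{def}\gamma'\le\tau(\tau+\widetilde\kappa-\kappa)+1\le4\tau^2-1 .$$

So each of the three blocked intervals contains a time $a_j'$ at which $|\gamma'-\gamma|\le4$.

For any path $\beta$,

$$\xi\cdot\langle\beta,e\rangle=e(a_2)\ \xi\cdot\Big(\frac{\beta^\circ_{a_2}-\beta^\circ_{a_1}}{a_2-a_1}-\frac{\beta^\circ_{a_3}-\beta^\circ_{a_2}}{a_3-a_2}\Big),$$

and $e(a_2)^2\le\min(a_2-a_1,a_3-a_2)$. Replace each $a_j$ by $a_j'$ inside the parentheses. By (15) this changes the right side by at most $C\Lambda(\beta)/\sqrt m$. The difference of slopes is the same for $\beta^\circ$ as for $\beta$. Hence the new expressions for $\beta=\gamma$ and $\beta=\gamma'$ differ by at most $C$. We conclude that

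$$|\widetilde\kappa+\tau-\kappa|\le C(\Lambda+\widetilde\Lambda+\tau)/\sqrt m+C .\qquad\square$$

Let $m_0$ be a large absolute constant. For $m\ge m_0$ and $C\le\tau\le N$, (16) implies

$$P\{\text{the triple is }4\tau^2\text{-blocked}\}\le2P\{|\kappa|\ge\tau/8\}+2P\{\Lambda\ge c\tau\sqrt m\}+q . \tag{17}$$

If $Ee^{|X|/\rho}\le2$ with $\rho\ge1$, then summing (12) over the dyadic intervals gives

$$P\{\Lambda\ge x\}\le C2^Je^{-x^2/(8\rho)} . \tag{18}$$

**Lemma 5.3.** *Assume (7), let $p=4/\chi$, and let $N$ be large in terms of $\chi$. Then every problem of length $\ell\le r$ satisfies $\|\Gamma\|_{L^p}\le R_1K\ell^\chi$, where $R\le R_1\le e^{C/\chi}$.*

*Proof.* Let $M=2^J$ be the least power of two with $2m_0M^{1/p-\chi}\le1/2$. Then $M\le e^{C/\chi}$. For $\ell\le M$ use (13).

For $\ell>M$ argue by induction. Let $\delta\le30N$ be the least number such that no $m_0$-triple of level $J$ is $\delta$-blocked. Put $\rho=RK\ell^\chi$. By Lemma 4.2, (12), (17) and (18),

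$$P\{\delta>x\}\le CM^4(e^{-cx/\rho}+q).$$

Hence $\|\delta\|_{L^p}\le C\rho/\chi$. By (13),

$$\Gamma\le M(\delta+30)+2m_0\max_{I'\text{ of level }J}\Gamma(I').$$

Apply the induction hypothesis to the induced problems. The last term then has $L^p$ norm at most $2m_0M^{1/p}R_1K(\ell/M)^\chi\le\frac12R_1K\ell^\chi$. So $R_1=CMR/\chi$ works. □

## 6. Proof of the bound below one half

Let $M_2$ be a large power of two. Let $M_1$ be a power of two that is large in terms of $M_2$. Both will be absolute constants. Put $M=M_1^2$ and $K=2M$, and choose $\chi\in[1/4,1/2)$ with $M-1/M\le M^{2\chi}$.

We prove by induction that every problem of length $r$ satisfies $\operatorname{Var}F\le K^2r^{2\chi}$. With Lemma 4.2 this gives the first case of Theorem 4.1.

The claim is trivial for $r\le M$. Let $r>M$. Then (7) holds, and $R$ and $R_1$ are bounded by absolute constants. Cut $I$ into $M$ equal *blocks* and put $s=K(r/M)^\chi$. It suffices to derive a contradiction from $\operatorname{Var}F>(M-1/M)s^2$.

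Let $F=\sum_SF_S$ be the orthogonal decomposition of [11], indexed by sets $S$ of blocks. The sum of $EF_S^2$ over the sets that contain a given block is the expected variance of the problem induced on that block. This is at most $s^2$. Thus $\sum_S|S|\,EF_S^2\le Ms^2$, and our assumption gives

$$\sum_{|S|\ge2}EF_S^2\le s^2/M,\qquad s^2/2\le EF_S^2\le s^2\quad\text{when }|S|=1 . \tag{19}$$

Let the *window* be the $M_1$ blocks that follow the midpoint of $I$. Cut it into $M_2$ equal *slabs*, and put $\rho=s\sqrt{M_1}$. By Lemma 4.2, $\Psi_{r/M}(t)\le Ct^2s^2$ for $|t|\le c/s$. So by (6), every problem made of $n$ blocks satisfies

$$E\exp\big(c|X|/(s\sqrt n)\big)\le2 . \tag{20}$$

**Step 1: a blocked triple is likely.** Fix a slab $I'$. Let $Y$ be $F$ minus its conditional mean given the steps outside $I'$. By (19), $EY^2\ge\rho^2/(2M_2)$. By (20), $EY^4\le C\rho^4/M_2^2$. Hence $E|Y|\ge c\rho/\sqrt{M_2}$.

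Since $\rho/\sqrt{M_2}\ge K$ is large, Lemma 5.1 gives $E\Gamma(I')\ge c\rho/\sqrt{M_2}$. Lemma 5.3 gives $\|\Gamma(I')\|_{L^2}\le C\rho/\sqrt{M_2}$. By the Paley-Zygmund inequality there is an absolute $c_0\in(0,1)$ such that each slab is $4\tau^2$-blocked with probability at least $c_0$, where

$$\tau^2=c_0\rho/\sqrt{M_2}.$$

Let $m=\lfloor c_0M_2/8\rfloor$. The expected number of blocked slabs is at least $c_0M_2$. Without a blocked $m$-triple there are at most $2m$ of them. So some $m$-triple of slabs is $4\tau^2$-blocked with probability at least $c_0/2$.

Apply (17), (18) and (20) to the problem induced on the window, with $2^J=M_2$ and any fixed $\xi$. This gives

$$c_0/2\le M_2^3\Big(2\max_{\text{triples}}P\{|\kappa|\ge\tau/8\}+CM_2e^{-c\sqrt{M_2}}+q\Big). \tag{21}$$

Fix $M_2$ so that $m\ge m_0$ and the middle term contributes at most $c_0/4$.

**Step 2: $\kappa$ is small.** Fix a triple and let $\phi=\pm(\tau/8)\xi e$. We claim that

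$$E(F^\phi-F)^2\le C\rho^2/\sqrt{M_1}. \tag{22}$$

The coupling of Section 4.3 is independent over the blocks. So the orthogonal decompositions of $F^\phi$ and $\widetilde F$ differ by at most $N^{-2}$ in $L^2$. By (19), the sets with $|S|\ne1$ contribute at most $Cs^2$ to the left side of (22).

Now fix a block. If it lies outside the window, let $\psi=0$. Otherwise let $\psi$ be the shear that equals $\phi$ on the block and is linear from each end of the block to the corresponding end of $I$.

The window has length $r/M_1$, and each side of the tent has length at least $cr/M_1$. So $|\phi|^2\le\tau^2r/M_1$, and the squared slope of $\phi$ is at most $C\tau^2M_1/r$. Consequently

$$\|\psi\|^2\le C\tau^2/M_1\le Cs/\sqrt{M_1}.$$

Apply (W2) in (8) only to the steps outside the block. Since $\phi=\psi$ on the block, this shows that the conditional means of $F^\phi$ and $F^\psi$ given the block differ by at most $2N^{-2}$. In particular the blocks outside the window contribute a negligible amount to (22).

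For a block in the window, let $\Phi(\lambda)=E[F^{\lambda\psi}\mid\text{block}]-EF$ and $T=M_1^{1/4}$. By the coupling and (19), $\|\Phi(\lambda)\|_{L^2}\le2s$ for $|\lambda|\le T$. The function $\Phi(\lambda)+\lambda^2\|\psi\|^2/2$ is convex. Its increment over $[0,1]$ therefore lies between its mean slopes over $[-T,0]$ and $[0,T]$. Hence

$$\|\Phi(1)-\Phi(0)\|_{L^2}\le C\big(s/T+T\|\psi\|^2\big)\le CsM_1^{-1/4}.$$

Summing the squares over the $M_1$ blocks of the window proves (22).

If $|\kappa|\ge\tau/8$, then $F^\phi-F\ge\tau^2/128$ for one of the two signs of $\phi$. By (22),

$$P\{|\kappa|\ge\tau/8\}\le CM_2/\sqrt{M_1}.$$

For large $M_1$ and $N$ this contradicts (21). □

## 7. Proof of the bound in high dimension

Let $\chi=A(\log d/d)^{1/9}$, and define

$$m=\lceil A_1\chi^{-2}\rceil,\qquad J=\lceil A_2\chi^{-2}\rceil,\qquad L=50J/\chi,$$

$$D_0=40mJL,\qquad D=A_3D_0\log D_0,\qquad z=\chi^2d/2000 .$$

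The absolute constants $A_1,A_2,A_3,A,d_0$ are chosen large, in this order. Thus $\chi$ is as small as we need. Since $D=O(\chi^{-7}\log(1/\chi))$, a large $A$ ensures

$$D\le z/100 .$$

This is the requirement that produces the exponent $1/9$. It also gives $J\le d$.

**Lemma 7.1.** *Consider a problem of length $r\ge2^J$. Suppose $1/N\le\vartheta\le1$ and $Ee^{\vartheta X}\le e^{2D}$. Then for $0\le t\le(1-\chi/2)\vartheta$,*

$$Q_t\{X\ge-z/\vartheta\text{ and some }m\text{-triple is }(4L/\vartheta)\text{-blocked}\}\le e^{-J}.$$

*Proof.* Fix a triple with tent $e$, and take $\tau^2=L/\vartheta$. Change units by multiplying values and costs by $\vartheta$, and $\tau$ and all the vectors $\langle\gamma,\cdot\rangle$ by $\sqrt\vartheta$. Now $\vartheta=1$ and $\tau^2=L$. The inequalities of Lemma 5.2 remain true, because their additive constants only shrink.

Let $\mathcal G$ be the event that

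$$|\langle\gamma,e\rangle|^2\le(1+\chi/10)d,\qquad|\langle\gamma,e_{I'}\rangle|^2\le4(d+j)\ \text{ for all }j\text{ and all }I'\text{ of level }j .$$

By (11) and Markov's inequality,

$$Q_1(\mathcal G^c)\le2e^{-\chi^2d/800}+\sum_j2^{j+1+d/2}e^{-d-j}\le Ce^{-5z/2}.$$

On $\{X\ge-z-L\}$ we have $tX\le X+z+L$. Therefore

$$Q_t\big(\mathcal G^c\cap\{X\ge-z-L\}\big)\le e^{z+L+2D}Q_1(\mathcal G^c)\le Ce^{-z-L}. \tag{23}$$

Choose $\xi$ uniformly from $\{\pm d^{-1/2}\}^d$, and then use the coupling for $\phi=\tau\xi e$. Each of the pairs $(W,\gamma)$ and $(\widetilde W,\widetilde\gamma)$ is independent of $\xi$. On $\mathcal G$, Hoeffding's inequality gives

$$P_\xi\{|\kappa|\ge x\}\le2\exp\Big(-\frac{x^2}{2(1+\chi/10)}\Big),$$

$$P_\xi\{\Lambda\ge x\}\le\sum_j2^{j+1}\exp\Big(-\frac{2^{(j-J)_+/2}\,d\,x^2}{8(d+j)}\Big).$$

Since $J\le\min(d,\tau^2)$, the last sum is at most $e^{-\tau^2}$ when $x=C_2\tau$, for an absolute constant $C_2$.

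Let $\mathcal A$ be the event that $\mathcal G$ holds, $X\ge-z$, and the triple is $4\tau^2$-blocked. On $\mathcal A$, with conditional probability at least $1/2$ over $\xi$, we have $|\kappa|\le4$ and $\Lambda\le C_2\tau$. When this happens off $\mathcal B$, Lemma 5.2 gives two conclusions. The first is

$$X\le\widetilde X+\tau^2/2+4\tau+1\le\widetilde X+L .$$

The second is that either $\widetilde\Lambda\ge C_2\tau$ or $|\widetilde\kappa|\ge(1-\chi/20)\tau$. For this we choose $A_1$ large and use $\tau\ge\chi^{-3/2}$.

Now integrate over $\xi$ with the copy $(\widetilde W,\widetilde\gamma)$ held fixed. Use (10), apply (23) to the copy, and note that $(1-\chi/20)^2/(1+\chi/10)\ge1-\chi/5$. The result is

$$\tfrac12Q_t(\mathcal A)\le q+e^{t(\tau^2/2+4\tau+1)}\Big(2e^{-(1-\chi/5)\tau^2/2}+e^{-\tau^2}+Ce^{-z-L}\Big).$$

Since $t\le1-\chi/2$, the right side is at most $q+Ce^{-\chi L/10}+Ce^{-z}\le Ce^{-5J}$. Add (23) and sum over the at most $8^J$ triples. □

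Put $K=2^{J+1}D$ and $\theta_r=D/(Kr^\chi)$. We prove by induction that

$$\Psi_r(\theta_r)\le D . \tag{24}$$

This implies $E|X|=2EX_+\le2(D+1)/\theta_r\le4Kr^\chi$. With Lemma 4.2 it gives the second case of Theorem 4.1.

For $r\le2^J$, (24) follows from $|X|\le2r$. Let $r>2^J$, fix a problem of length $r$, and put $\theta=\theta_{r/2}$. Then $\theta_r\le(1-\chi/2)\theta$. By (6),

$$Ee^{\theta X}\le e^{2D},\qquad\text{and so}\qquad\theta EX_-=\theta EX_+\le2D+1\le z/30 .$$

**Step 1: intervals of level $J$.** Hypothesis (7) holds with $4K$ in place of $K$, and $4Kr^\chi\le8D/\theta$. Put

$$\rho_j=8R_1D\,2^{-j\chi}/\theta .$$

By Lemmas 4.2 and 5.3, problems of length $2^{-j}r$ satisfy $Ee^{|X|/\rho_j}\le2$ and $\|\Gamma\|_{L^p}\le\rho_j$, with $p=4/\chi$.

We have $\log R_1\le C/\chi$, and $\log(mD)\le1/\chi$ for large $d$. So a large $A_2$ ensures

$$2^{J\chi/2}\ge32mR_1D,\qquad e^J\ge s_0:=(8R_1D)^2 .$$

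Let $I'$ have level $J$ and let $0\le t\le\theta$. Given the steps outside $I'$, the measure $Q_t$ is the tilt of the induced problem. Its density has $L^2$ norm at most $\sqrt2$, because $2t\rho_J\le1$. By Cauchy-Schwarz, $Q_t[\Gamma(I')^{p/2}]\le\sqrt2\,\rho_J^{p/2}$.

Let $\Gamma^*$ be the maximum of $\Gamma(I')$ over level $J$. It follows that

$$Q_t[2m\Gamma^*]\le4m\,2^{J\chi/2}\rho_J\le1/\theta .$$

**Step 2: the total cost of detours.** Let $\vartheta\le1$, and suppose that no $m$-triple is $(4L/\vartheta)$-blocked. Starting from $I$, halve each blocked interval until level $J$ is reached. This partitions $I$ into at most $4mJ+1$ intervals. They are all unblocked, except for at most $2m$ of level $J$. By (13),

$$\Gamma\le D_0/\vartheta+2m\Gamma^* .$$

Apply Lemma 7.1 with $\vartheta=\theta$. The density of $Q_t$ is at most 1 where $X<0$. Hence for $0\le t\le\theta_r$,

$$Q_t\{\Gamma>2D_0/\theta\}\le e^{-J}+P\{X<-z/\theta\}+1/D_0\le\tfrac12 .$$

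Next apply the lemma with $t=0$ and $\vartheta=\theta/s$, for $1\le s\le s_0$. This is allowed for large $N$, and it gives

$$P\{\Gamma-2m\Gamma^*>sD_0/\theta\}\le e^{-J}+P\{X_->sz/\theta\}.$$

Integrate over $s$. For $s>s_0$ use $E\Gamma^2\le\rho_0^2=s_0/\theta^2$. We obtain

$$E\Gamma\le\frac1\theta+\frac{D_0}\theta\Big(1+s_0e^{-J}+\frac{\theta EX_-}z\Big)+\frac{\theta\,E\Gamma^2}{s_0D_0}\le\frac{5D_0}\theta .$$

**Step 3: closing the induction.** Write $Z(t)=Ee^{tX}$. By Step 2 and Lemma 5.1 there is $g=CD_0/\theta$ such that $EX_+\le g$ and

$$\tfrac12e^{-tg}Z(t)\le Ee^{t\min(X,X')}\qquad\text{for }0\le t\le\theta_r .$$

The right side is at most $e^{12tg}+Z(t)P\{X'>12g\}\le e^{12tg}+Z(t)/12$. So $Z(t)\le C$ for $t\le1/g$.

The right side is also at most $Z(t/2)^2$. So for $1/g\le t\le\theta_r$,

$$t^{-1}\log Z(t)\le(t/2)^{-1}\log Z(t/2)+2g .$$

Start from $t=\theta_r$ and halve $t$ until it falls below $1/g$. This takes at most $C\log D_0$ steps. Therefore $\log Z(\theta_r)\le CD_0\log D_0$, which is at most $D$ for large $A_3$. This proves (24) and completes the proof of Theorem 4.1. □

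## 8. Proofs of the limit theorems

From now on constants may depend on $d$ and on the exponents. Write

$$\Delta(a,a')=\mathbf H(a,a')-G(a'-a).$$

**Lemma 8.1.** *Let $\chi>\chi_d$ and $A<\infty$. With overwhelming probability in $\ell$, we have $|\Delta(a,a')|\le\ell^\chi$ for all $a\le a'$ such that $|a|\le\ell^A$ and $|a'-a|\le A\ell$.*

*Proof.* Fix $\chi'\in(\chi_d,\chi)$. Each box lies between two boxes with corners on a grid of mesh $\ell^{-\nu}$, the inner one possibly empty. Their volumes differ by at most 1. There are only polynomially many grid boxes, so it suffices to treat one of them, of volume $s^\nu$ say.

If $s\ge\ell^{\chi'}$, use (1) with the exponent $\chi'$. Otherwise the height of the box is stochastically dominated by $H_{\ell^{\chi'}}$. Then both terms of $\Delta$ are $O(\ell^{\chi'})$ w.o.p. □

Call $z$ a *way point* of $[a,a']$ if it lies on the polygonal line from $a$ to $a'$ through some longest chain. Then $\mathbf H(a,a')\le\mathbf H(a,z)+\mathbf H(z,a')$. Let $\lambda_+$ and $\lambda_-$ be the largest and smallest of the ratios $(z_i-a_i)/(a_i'-a_i)$. The inequality of arithmetic and geometric means gives

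$$G(z-a)+G(a'-z)\le G(a'-a)\Big(1-\nu^{-1}\big(\sqrt{\lambda_+}-\sqrt{\lambda_-}\big)^2\Big).$$

(For the first term, replace both $\lambda_+$ and $\lambda_-$ by their geometric mean before applying it.)

Suppose all sides of the box are comparable to $\ell$. Let $\bar z$ be the point of its diagonal with the same coordinate sum as $z$. On the event of Lemma 8.1 we get $(\sqrt{\lambda_+}-\sqrt{\lambda_-})^2\le C\ell^{\chi-1}$. Hence every way point satisfies

$$|z-\bar z|\le C\big(|z-a|\,\ell^\chi\big)^{1/2}. \tag{25}$$

By symmetry the same bound holds with $|a'-z|$ in place of $|z-a|$.

The next proposition is proved in the appendix.

**Proposition 8.2.** *Suppose $0<\chi_d<\chi\le3/5$, and put $\eta=\chi_d/200$. Let $N$ be the power of two in $(n^\eta/2,n^\eta]$, and let $B=(n/N)^\chi$. For large $n$ there are weights satisfying (W1) and (W2), built from the Poisson process, such that*

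$$|H_n-c_\nu n-BF|\le B\qquad\text{w.o.p.}$$

*Here $F$ is the value of the problem of length $N$ with both ends fixed at $0$.*

*Proof of Theorem 2.1.* Let $\chi_0$ be either of the exponents in Theorem 4.1, and suppose $\chi_d>\chi_0$. Choose $\chi>\chi_d$ and $\chi'$ so that

$$(1-\eta)\chi+\eta\chi_0<\chi'<\chi_d .$$

By Proposition 8.2 and Theorem 4.1, w.o.p. $H_n$ is within $o(n^{\chi'})$ of a deterministic number. Since $EH_n^2$ grows only polynomially, $|H_n-EH_n|\le n^{\chi'}$ w.o.p.

It remains to locate the mean. We have

$$H_{2n}\le\max_z\{\mathbf H(0,z)+\mathbf H(z,2n\mathbf 1)\},$$

where $z\in[0,2n\mathbf 1]$ has coordinate sum $\nu n$. Both boxes have volume at most $n^\nu$. Rounding $z$ to a grid of mesh $n^{-\nu}$ encloses them in polynomially many boxes of volume at most $n^\nu+1$. A box of volume $n^\nu+1$ has mean height at most $EH_n+1$. A union bound therefore gives

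$$EH_{2n}\le2EH_n+Cn^{\chi'}.$$

Divide by $2n$ and sum over the scales $2^jn$. This gives $0\le c_\nu n-EH_n\le Cn^{\chi'}$. Hence $\chi_d\le\chi'$, a contradiction.

So $\chi_d\le\chi_0$. The dimensions $d<d_0$ are covered by enlarging the constant $C$ in the theorem. □

*Proof of Theorem 3.1.* Lemma 8.1 of [14] says that, almost surely, there is a bounded set of macroscopic points $y$ to which the supremum (2) for $\sigma_n(nx,nt)$ can be restricted, for all $(x,t)\in\mathcal K$ and all large $n$. The same holds for both suprema in (3). This follows from assumptions 1–3, since $G(x-y,t)\le C|x-y|^{d/(d+1)}$.

On this bounded set apply our Lemma 8.1, with an exponent between $\chi_d$ and $\chi$. The Borel-Cantelli lemma gives (4). Consequently, with $y\le x$ restricted to the bounded set,

$$\zeta_n(x,t)=\sup_y\Big\{\zeta_n(y,0)-n^{1-\chi}\big[u(x,t)-u_0(y)-G(x-y,t)\big]\Big\}+o(1).$$

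The expression in square brackets is continuous and nonnegative, and it vanishes exactly on $\mathcal I(x,t)$. This proves (a).

For (b), the random bounded set lies in a fixed compact set with probability close to one. If $\zeta_n(\cdot,0)\to\zeta$ uniformly on that compact set, then the supremum converges to $\max_{\mathcal I(x,t)}\zeta$. The extended continuous mapping theorem completes the proof. □

## 9. Technical appendix: coarse graining of the Poisson order

We prove Proposition 8.2. Put $b=n/N$, so that $B=b^\chi$, and let $w=(\nu bB/c_\nu)^{1/2}$. The choice of $\eta$ gives, for large $n$,

$$w\le Cb^{4/5},\qquad w/b\asymp B/w\le Cb^{-1/5},\qquad\min(B^{1/5},b^{1/10})\ge N^{30}. \tag{26}$$

Identify the hyperplane orthogonal to $\mathbf 1$ isometrically with $\mathbf R^d$, and write $\pi(s,x)=sb\mathbf 1+wx$. In these coordinates the Poisson points with $k-1\le s\le k$ form the process $\Pi_k$. Taylor expansion gives

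$$G(\pi(1,x))=c_\nu b-\tfrac12B|x|^2+O(B|x|^3w/b),\qquad|x|\le4N^4 . \tag{27}$$

For $|x|,|y|\le2N^4$, define $W_k(x,y)$ as $B^{-1}\Delta(\pi(k-1,x),\pi(k,y))$ with two modifications. Only chains inside the tube of (W1) are counted, and the result is truncated to $[-1,1]$. For all other $(x,y)$ put $W_k(x,y)=-1$. Then (W1) holds.

Let $\mathcal E$ be the event that the conclusion of Lemma 8.1 holds at the three scales $\ell=n,b,w$, with a large $A$ and an exponent in $(\chi_d,\chi)$. This event has overwhelming probability. On $\mathcal E$, by (25), the longest chains of the boxes above stay within $o(w)$ of their diagonals. Also $|\Delta|\le B$ for these boxes. So neither modification has any effect on $\mathcal E$.

**The approximation.** On $\mathcal E$ the way points of $[0,n\mathbf 1]$ are within $Nw$ of the diagonal, by (25). Almost surely no Poisson point has an integer coordinate $s$. Hence

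$$H_n=\max_\beta\sum_{k=1}^N\mathbf H\big(\pi(k-1,\beta_{k-1}),\pi(k,\beta_k)\big),$$

where the maximum is over paths with $\beta_0=\beta_N=0$ and $|\beta_k|\le N$. By (5), the maximizers of the coarse-grained problem also lie in this set. Now (27) gives

$$|H_n-c_\nu n-BF|\le CBN^4w/b\le B .$$

**Verification of (W2).** Given $v$ and $v'$, let $T$ be the diagonal matrix of determinant one whose entries are proportional to the coordinates of $\pi(1,v'-v)$. The map $\Theta(z)=wv+Tz$ preserves volume and order. Build $\widetilde W_1$ from the preimage of the Poisson process under $\Theta$, so that

$$\widetilde\Delta(a,a')=\Delta(\Theta a,\Theta a').$$

Put $h=N^8B$. Since $v'-v$ is orthogonal to $\mathbf 1$, the entries of $T$ are $1+w(v'-v)_i/b+O(h/b)$. So for $|x|,|y|\le N^4$,

$$\Theta\pi(0,x)=\pi(0,x+v)+O(h),\qquad\Theta\pi(1,y)=\pi(1,y+v')+O(h).$$

The event $\mathcal E$ holds for both Poisson processes with probability at least $1-N^{-\log N}$. Thus it suffices to prove the following statement on $\mathcal E$. If $|a|\le n$ and $a'-a=b\mathbf 1+O(N^4w)$, then moving one corner of $[a,a']$ by $O(h)$ changes $\Delta$ by at most $BN^{-5}$. By symmetry we need only a lower bound for $\Delta(\hat a,a')-\Delta(a,a')$, where $\hat a=a+O(h)$.

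Take a way point $z$ of $[a,a']$ such that $z-a$ has coordinate sum $\nu w$. By (25) and (26),

$$z-a=w\mathbf 1+O(\sqrt{wB}),\qquad h=o(\sqrt{wB}).$$

In particular $z\ge\hat a$. Rerouting the chain between the corner and $z$ gives

$$\mathbf H(\hat a,a')-\mathbf H(a,a')\ge\mathbf H(\hat a,z)-\mathbf H(a,z)-1\ge G(z-\hat a)-G(z-a)-2w^\chi-1 .$$

The gradient of $G$ is homogeneous of degree zero and smooth near $\mathbf 1$. So both $G(z-\hat a)-G(z-a)$ and $G(a'-\hat a)-G(a'-a)$ equal

$$\nabla G(\mathbf 1)\cdot(a-\hat a)+O\big(h\sqrt{B/w}\big).$$

By (26),

$$\Delta(\hat a,a')-\Delta(a,a')\ge-C\big(B^{4/5}+BN^8b^{-1/10}\big)\ge-BN^{-5}.$$

This proves (W2) and Proposition 8.2. □
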